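# APPROXIMATION OF CONFORMAL MAPS AND THEIR DERIVATIVES BY SQUARE TILINGS WITH PRESCRIBED COMBINATORICS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the square tilings of Schramm and of Cannon, Floyd and Parry, when built on the union jack triangulation, converge to the conformal map of any Jordan quadrilateral onto a rectangle. First derivatives and rescaled side lengths converge uniformly on compacta, and all derivatives converge off an explicit set. We also find the limit for every doubly periodic triangulation; for the hexagonal one it is never conformal.

## 1 INTRODUCTION

In [S] and [CFP] it was proved that every triangulated quadrilateral is realized by a tiling of a rectangle by squares, with one square for each vertex and a contact for each edge. This "finite Riemann mapping theorem" is the counterpart for squares of the circle packing theorem. Circle packings modelled on a fine hexagonal lattice approximate the Riemann map [RS], its derivative [H], and its higher derivatives [HS]. The corresponding question for squares was considered in [S], where it was observed that the hexagonal lattice does not appear to produce conformal maps. To our knowledge the limit has not been identified, and no periodic pattern has been shown to work.

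Here we answer the question affirmatively. The pattern to use is the *union jack* triangulation, obtained by drawing both diagonals in every cell of the square grid. For this pattern we prove analogues of all three circle packing results (Theorem 3.1). We also determine the limit for an arbitrary doubly periodic pattern (Theorem 3.2), which explains the failure of the hexagonal one.

The closest earlier convergence theorems, [GP] and [BP], concern the tilings of [BSST]. There the tiles correspond to the edges of an electrical network, their contacts are not prescribed, and their coordinates solve linear equations. With prescribed contacts the problem is nonlinear and nonsmooth, and Cannon's theory [C] recovers conformal moduli only up to a bounded factor. We identify the limit by homogenization, together with a duality argument of the kind used by Keller [K] for planar composites. Derivatives are controlled by an exact inequality, Lemma 3.6: in a union jack tiling the abscissa of the right side of a square is a discrete subharmonic function.

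Section 2 contains the terminology and the background facts. The theorems are stated and proved in Section 3.

## 2 Square Tiling Overview

A *quadrilateral* is a Jordan domain with four distinct marked boundary points, its *corners*. The closed arcs between them are called, in positive order, the bottom, right, top and left sides. A *triangulated quadrilateral* is a finite simplicial complex $\mathbb K$ that triangulates a closed quadrilateral and has the corners among its vertices.

**Definition 2.1.** *A square tiling for $\mathbb K$ is a family of squares $Z_v=[l_v,r_v]\times[b_v,t_v]$, indexed by the vertices and possibly reduced to points, such that*

(i) *the $Z_v$ have disjoint interiors, and their union is a rectangle $[0,W]\times[0,H]$ with $WH=1$;*

(ii) *$Z_u\cap Z_v\neq\emptyset$ whenever $u$ and $v$ are neighbors;*

(iii) *if $v$ lies on a side of $\mathbb K$, then $Z_v$ meets the corresponding side of the rectangle.*

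We write $s_v$ for the side length of $Z_v$, so that $\sum s_v^2=1$. The *tiling map* sends each vertex $v$ to the center of $Z_v$ and is affine on triangles.

**Theorem 2.2** ([S]; see also [CFP]). *Every triangulated quadrilateral has a square tiling. The numbers $W$ and $s_v$ are uniquely determined.*

A *system* on a complex is a family of compact intervals $J_v$ such that $J_u\cap J_v\ne\emptyset$ for all neighbors $u,v$. A system on $\mathbb K$ is *admissible* if $0\in J_v$ on the left side and $W\in J_v$ on the right side. The projections $I_v=[l_v,r_v]$ form an admissible system. The next two lemmas hold equally for the vertical projections. The first is the extremal property of [S] and [CFP].

**Lemma 2.3.** *Every admissible system satisfies $\sum|J_v|^2\ge 1+\sum(|J_v|-s_v)^2$.*

*Proof.* For $0<y<H$ let $A_y$ be the set of vertices whose squares meet the horizontal line at height $y$. This set meets every edge path from bottom to top. Since $\mathbb K$ is a triangulation, the Hex theorem shows that $A_y$ contains a path from left to right. Hence $\sum_{v\in A_y}|J_v|\ge W$. Integration in $y$ gives $\sum s_v|J_v|\ge1$, which is equivalent to the assertion. $\square$

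**Lemma 2.4.** *Let $A$ be a set of vertices, and let $J$ be a compact interval containing $I_u$ for every $u\notin A$ adjacent to $A$. Suppose that $0\in J$ if $A$ meets the left side, and that $W\in J$ if $A$ meets the right side. Then $I_v\subset J$ for all $v\in A$.*

*Proof.* For $v\in A$ replace $I_v$ by its image under the nearest point retraction onto $J$. The result is admissible and no length has increased. By Lemma 2.3 no length has changed, so every nondegenerate $I_v$, $v\in A$, lies in $J$.

Suppose that $v\in A$ and $I_v=\{x\}$ with $x\notin J$. Then every neighbor of $v$ also belongs to $A$ and has the interval $\{x\}$. By connectedness this holds for all vertices, which is impossible. $\square$

Now let $\mathbb T$ be a locally finite straight-edge triangulation of $\mathbf C$ invariant under a lattice $\Lambda$. We scale it so that a fundamental parallelogram $P_0$ has area one, and we choose representatives $v_1,\dots,v_k$ of the orbits of vertices. For $\xi\in\mathbf R^2=\mathbf C$, a system on $\mathbb T$ has *slope* $\xi$ if $J_{v+\lambda}=J_v+\xi\cdot\lambda$ for all $\lambda\in\Lambda$.

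**Definition 2.5.** *Let $\mathcal C$ be the set of pairs $(\xi,\sigma)\in\mathbf R^2\times\mathbf R^k$ for which some system of slope $\xi$ has $|J_{v_j}|=\sigma_j$ for all $j$. Put*
$$N(\xi)=\min\{|\sigma|:(\xi,\sigma)\in\mathcal C\},$$
*where $|\sigma|$ is the euclidean norm.*

The set $\mathcal C$ is a linear image of a polyhedral cone, so it is a closed convex cone. It is invariant under $\xi\mapsto-\xi$. Following edge paths from $v_1$ to its translates by the two generators of $\Lambda$ gives $|\xi|\le C|\sigma|$ on $\mathcal C$. Thus $N$ is a norm.

**Lemma 2.6.** $|\det(\xi,\eta)|\le N(\xi)N(\eta)$.

*Proof.* Assume $\det(\xi,\eta)\ne0$, and take minimizing systems $J,J'$ of slopes $\xi,\eta$. Pairwise intersecting intervals have a common point. We may therefore send the barycenter of each simplex to a point common to the rectangles $J_v\times J'_v$ of its vertices, and extend affinely over the barycentric subdivision.

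This map takes values in the union of the rectangles. It stays a bounded distance from the invertible map $z\mapsto(\xi\cdot z,\eta\cdot z)$, so it is onto. The rectangles thus form a covering of the plane which is periodic under a lattice of covolume $|\det(\xi,\eta)|$. Hence $|\det(\xi,\eta)|\le\sum_j|J_{v_j}||J'_{v_j}|\le N(\xi)N(\eta)$. $\square$

Two standard facts complete our preparations.

**Fact 2.7.** *Let $\Omega$ be a quadrilateral, and let $g\in C(\overline\Omega)\cap W^{1,2}(\Omega)$ map $\overline\Omega$ into a closed rectangle $R$, each side into the corresponding side. Then $\int_\Omega\det Dg=\operatorname{area}R$.*

Indeed, $g$ has degree one over the interior of $R$. Mollification gives $\int\psi(g)\det Dg=\int\psi$ for $\psi\in C_c(\operatorname{int}R)$. Now let $\psi$ increase to $1$, and note that $\det Dg=0$ almost everywhere on $g^{-1}(\partial R)$.

For a function $g$ on $\mathbf Z[i]$, let $\Delta g(v)$ be the sum of its values at the four nearest neighbors minus $4g(v)$. We call $g$ *subharmonic* where $\Delta g\ge0$. Its first differences are denoted by $\nabla g$, and $B_m(v)$ is the set of lattice points within distance $m$ of $v$. Maxima and oscillations over $B_m(v)$ are understood to include the points adjacent to it. The following are consequences of the usual estimates for the potential kernel, Green's function and harmonic measure [L, §§1.6–1.7].

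**Fact 2.8.**

(1) *There is a function $a$ with $\Delta a=\delta_0$, $|a(v)|\le C\log(2+|v|)$ and $|\nabla a(v)|\le C/(1+|v|)$.*

(2) *If $g$ is harmonic in $B_m(v)$ and $m\geq 2j$, its differences of order $j$ at $v$ are at most $C_jm^{-j}\max|g|$.*

(3) *If $\rho\ge1$, $q\ge2$ and $g$ is subharmonic in $B_{q\rho}(v)$, then*
$$\sum_{B_\rho(v)}\Delta g\le\frac C{\log q}\operatorname*{osc}_{B_{q\rho}(v)}g.$$

(4) *If $g\ge0$ is subharmonic in $B_m(v)$, then $g(v)\le Cm^{-2}\sum_{B_m(v)}g$.*

## 3 The Main Result

Let $\Omega$ be a quadrilateral, let $\mathbb T$ be as in Section 2, and let $\epsilon_n\to0$. Let $\mathbb K_n$ be subcomplexes of $\epsilon_n\mathbb T$ that triangulate quadrilaterals $\Omega_n$. We call $\{\mathbb K_n\}$ an *approximating sequence* if homeomorphic parametrizations of $\partial\Omega_n$ converge uniformly to one of $\partial\Omega$, with the same four parameter values giving the corners. No regularity of $\partial\Omega$ is required.

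Let $f_n$ be the tiling maps. We say that $f_n\to f$ *uniformly on* $\overline\Omega$ if $f_n(z_n)\to f(z)$ whenever $z_n\in\overline\Omega_n$ and $z_n\to z$. In that case
$$\eta_n:=\sup_{\overline\Omega\cap\overline\Omega_n}|f_n-f|\longrightarrow0.$$

The union jack triangulation has *principal* vertices $\mathbf Z[i]$, of degree eight, and *central* vertices $\mathbf Z[i]+\frac{1+i}2$, of degree four. Our main result is the following.

**Theorem 3.1.** *Let $\mathbb T$ be the union jack triangulation and $\{\mathbb K_n\}$ an approximating sequence for $\Omega$. Let $f$ be the conformal map of $\Omega$ onto a rectangle $(0,W)\times(0,H)$ of area one that takes sides to corresponding sides.*

(1) *The maps $f_n$ converge to $f$ uniformly on $\overline\Omega$.*

(2) *Put $\theta_n=\eta_n+\epsilon_n\log(1/\epsilon_n)$. Uniformly on each compact subset of $\Omega$ we have $Df_n=Df+O(\theta_n)$ and*
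$$\frac{s_v}{\epsilon_n}=O(\theta_n)+\begin{cases}\max(|\operatorname{Re}f'(v)|,|\operatorname{Im}f'(v)|),&v\text{ principal},\\ \min(|\operatorname{Re}f'(v)|,|\operatorname{Im}f'(v)|),&v\text{ central}.\end{cases}$$

(3) *Let $\Omega^*=\{z\in\Omega:|\operatorname{Re}f'(z)|\ne|\operatorname{Im}f'(z)|\}$. On each compact subset of $\Omega^*$, the restrictions of $f_n$ and $s/\epsilon_n$ to the principal vertices are discrete harmonic for large $n$. Their difference quotients of every order converge there uniformly to the corresponding derivatives of their limits.*

Part (1) will be deduced from a result for general patterns.

**Theorem 3.2.** *Let $\mathbb T$ be any doubly periodic triangulation, with norm $N$, and let $\Omega$ be a quadrilateral. There is exactly one quasiconformal map $f=x+iy$ of $\Omega$ onto a rectangle $(0,W)\times(0,H)$ of area one that takes sides to corresponding sides and satisfies*
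$$(3.1)\qquad N(\nabla x)^2=N(\nabla y)^2=\det Df\quad\text{almost everywhere}.$$
*For every approximating sequence, $f_n\to f$ uniformly on $\overline\Omega$. If $\mathbb T$ and $\Lambda$ are invariant under $z\mapsto iz$, then $f$ is conformal.*

Two examples illustrate these statements.

*Remark* 3.3. The formulas in Theorem 3.1(2) describe the classical Pythagorean tilings by squares of two sizes. For each $c\ne0$ there is such a tiling with union jack contacts and centers $cv$. Its side lengths are the larger and the smaller of $|\operatorname{Re}c|$ and $|\operatorname{Im}c|$.

*Remark* 3.4. For the hexagonal triangulation, $N(\xi)^2=(2/\sqrt3)|\xi|^2\cos^2\phi$, where $\phi\in[0,\pi/6]$ is the angle between $\xi$ and the nearest edge direction. A nonzero conformal differential satisfying (3.1) would give $N(\xi)=N(i\xi)=|\xi|$. The first equality forces $\phi=\pi/12$, and then the second fails. So for every $\Omega$ the hexagonal limit exists, but its differential is conformal almost nowhere.

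The proofs require three lemmas. The first is a length–area argument, as in [RS].

**Lemma 3.5.** *Let $\{\mathbb K_n\}$ be an approximating sequence, let $\delta$ be small, and let $n$ be large, with $\epsilon_n<\delta$. If $S\subset\overline\Omega_n$ is connected and has diameter less than $\delta$, then the squares belonging to the vertices of the triangles that meet $S$ all lie in one square of side $C(\log(1/\delta))^{-1/2}$.*

*Proof.* Fix $z\in S$. Let $V(\rho)$ consist of the vertices of those triangles of $\mathbb K_n$ that meet the circle $\{|\zeta-z|=\rho\}$, and put $\ell(\rho)=\sum_{V(\rho)}s_v$. For $\rho\ge\epsilon_n$ the set $V(\rho)$ has at most $C\rho/\epsilon_n$ elements. A given vertex belongs to it only for $\rho$ in an interval of length $C\epsilon_n$. By the Cauchy–Schwarz inequality,
$$\int_\delta^{\sqrt\delta}\ell(\rho)^2\,\frac{d\rho}\rho\le C\sum s_v^2=C.$$
Choose $\rho\in(\delta,\sqrt\delta)$ with $\ell(\rho)^2\le C/\log(1/\delta)$.

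The closed disc of radius $\rho$ about $z$ does not meet two opposite sides of $\Omega_n$. The union $F$ of the sides that it misses is therefore connected, and $F$ meets every side. The circle separates $S$ from $F$ in $\overline\Omega_n$. Since a closed disc is unicoherent, one component $\Gamma$ of its intersection with $\overline\Omega_n$ already does so.

Let $V$ consist of the vertices of the triangles that meet $\Gamma$. It spans a connected graph, so $J=\bigcup_{v\in V}I_v$ is an interval of length at most $\ell(\rho)$. Let $A$ be the set of vertices in the component of $\overline\Omega_n\setminus\Gamma$ containing $S$. Every vertex outside $A$ and adjacent to $A$ lies in $V$. A side that meets $A$ also meets $F$, hence $\Gamma$, and so contains a vertex of $V$. Lemma 2.4 now gives $I_v\subset J$ on $A\cup V$. This set contains the vertices of all triangles that meet $S$. The vertical projections are treated in the same way. $\square$

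The other two lemmas concern the union jack triangulation, scaled so that its principal vertices are $\mathbf Z[i]$. Call a principal vertex *deep* if all vertices of $\mathbb T$ within distance $3$ of it are interior vertices of $\mathbb K$.

**Lemma 3.6.** *The restrictions of $r$, $-l$, $t$ and $-b$ to the principal vertices are subharmonic at every deep vertex. Consequently so is $s=r-l=t-b$.*

*Proof.* By symmetry it suffices to treat $r$. For an interior central vertex $w$, the least length of an interval meeting the intervals of its four neighbors is
$$(3.2)\qquad g_w=\Big(\max_{u\sim w}l_u-\min_{u\sim w}r_u\Big)_+ .$$
Lemma 2.3 shows that $s_w=g_w$. It also shows that the sum of the squared lengths cannot decrease if we vary interior principal intervals, preserving their intersections with one another, and reset the adjacent central intervals according to (3.2).

Let $v$ be deep. Number its principal neighbors cyclically modulo $4$, and call their intervals $[l_k,r_k]$. Translate so that $r_v=0$. Then
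$$(3.3)\qquad l_k\le0,\qquad r_k\ge-s_v,$$
and we must prove that $\Sigma:=r_1+r_2+r_3+r_4\ge0$. This is clear if $s_v=0$, so assume $s_v>0$. Define the disjoint sets
$$A=\{k:l_k=0\},\qquad D=\{k:r_k<0\}.$$

For small $\tau>0$, move $r_v$ and all $l_k$, $k\in A$, from $0$ to $-\tau$. Neighboring principal intervals still intersect. We record the changes of the squared lengths, divided by $2\tau$, as $\tau\to0$.

The vertex $v$ contributes $-s_v$, and each $k\in A$ contributes $r_k$. Central vertices not adjacent to $v$ contribute at most $0$, since their neighbors' intervals have only grown.

Consider the central vertex $w$ between the neighbors $k$ and $k+1$, and let $d$ be the corner of its cell opposite $v$. The new value of $g_w$ is at most $\max(g_w,l_d+\tau)$. Moreover $g_w\ge(l_d)_+$ and $l_d\le\min(r_k,r_{k+1})$. So $w$ contributes at most
$$p_k=\big(\min(r_k,r_{k+1})\big)_+ .$$
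More is true if one of $k,k+1$ lies in $A$ and the other, say $j$, lies in $D$. Then $I_v$ and $I_d$ both contain $[r_j,0]$. Hence $g_w$ changes from $-r_j$ to $-r_j-\tau$, and $w$ contributes $r_j$.

The total is nonnegative, so
$$(3.4)\qquad s_v\le\sum_{k\in A}\Big(r_k+\sum_{j\in D,\ j=k\pm1}r_j\Big)+\sum_{k=1}^4p_k .$$

If $D$ is empty there is nothing to prove, and (3.4) excludes $D=\{1,2,3,4\}$. Up to symmetry four cases remain.

*Case $D=\{4\}$.* Here $\sum p_k\le r_1+r_3$. If $A\subset\{2\}$, then (3.3) and (3.4) give $-r_4\le r_1+r_2+r_3$. Otherwise they give $-r_4\le2(r_1+r_2+r_3)+r_4$. Either way $\Sigma\ge0$.

*Case $D=\{3,4\}$.* Here $\sum p_k=p_1=\min(r_1,r_2)$. If $p_1\ge s_v$, then $\Sigma\ge0$ by (3.3). If $p_1<s_v$, then $A\ne\emptyset$. For $A=\{1,2\}$ we obtain $\Sigma\ge s_v-p_1>0$. For $A=\{1\}$ we obtain $-r_3\le s_v\le r_1+r_4+r_2$, and $A=\{2\}$ is symmetric.

*Case $D=\{2,4\}$.* All $p_k$ vanish, so $r_k+r_2+r_4>0$ for some $k\in\{1,3\}$. The remaining term of $\Sigma$ is nonnegative.

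*Case $D=\{2,3,4\}$.* All $p_k$ vanish, so $A=\{1\}$ and $-r_3\le s_v\le r_1+r_2+r_4$. $\square$

The tiling also ties side lengths to differences of centers. Let $c_v$ be the center of $Z_v$, and put $\|z\|=\max(|\operatorname{Re}z|,|\operatorname{Im}z|)$. Then
$$(3.5)\qquad\big|\,s_v-\|c_{v+1}-c_v\|\,\big|\le|s_{v+1}-s_v| .$$
Indeed, $\|c_{v+1}-c_v\|\le(s_v+s_{v+1})/2$, with equality unless one of the squares is a point. Combining (3.5) with subharmonicity, we show that the coordinates of the tiling are very close to harmonic functions.

**Lemma 3.7.** *Let $m$ be large. Suppose that all points of $B_m=B_m(0)$ are deep and that $\max_{B_m}s\le S$. For each $g\in\{r,-l,t,-b\}$ there is a function $h_g$, harmonic in $B_{m/2}$, such that*
$$|g-h_g|\le CS\log m\ \text{ on }B_{m/2},\qquad|\nabla(g-h_g)|\le CS\,\frac{\log m}m\ \text{ on }B_{m/8}.$$
*The constant $C$ is absolute.*

*Proof.* Dilate the tiling so that $S=1$. Let $\mu$ be $\Delta s$ restricted to $B_{m/2}$. By Lemma 3.6 we have $0\le\Delta g\le\mu$ there, and by Fact 2.8(3) the total mass of $\mu$ is at most $C$. Put
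$$h_g(v)=g(v)-\sum_{u\in B_{m/2}}a(v-u)\Delta g(u),\qquad e(v)=\sum_u\frac{\mu(u)}{1+|u-v|}.$$
The first estimate follows from Fact 2.8(1). We also have $e\le C$ and $|\nabla(g-h_g)|\le Ce$. It remains to improve the bound on $e$.

Since $|\nabla g|\le2$, the oscillation of $h_g$ on $B_{m/2}$ is $O(m)$. Its second differences on $B_{m/3}$ are thus $O(1/m)$. The harmonic function $h_r+h_{-l}$ equals $s+O(\log m)$, so its first differences on $B_{m/3}$ are $O(m^{-1}\log m)$. Hence $|\nabla s|\le C(e+m^{-1}\log m)$ there.

Put $h=\frac12(h_r-h_{-l})+\frac i2(h_t-h_{-b})$. By (3.5),
$$(3.6)\qquad s_v=\|h(v+1)-h(v)\|+O\big(e(v)+m^{-1}\log m\big),\qquad v\in B_{m/3}.$$
The first term on the right is Lipschitz in $v$ with constant $C/m$.

Let $M(\alpha)$ be the largest value of $e(v)$ with $|v|\le\alpha$. Take $d>0$ with $\alpha+d\le m/4$, a point $v\in B_\alpha$, and $q\ge2$. For $1\le\rho\le d/(2q)$, Fact 2.8(3) and (3.6) give
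$$\mu(B_\rho(v))\le\frac C{\log q}\Big(\frac{q\rho}m+M(\alpha+d)+\frac{\log m}m\Big).$$
Divide by $\rho$ and sum over the powers of two in this range. The mass outside the largest of these discs contributes at most $Cq/d$ to $e(v)$. Therefore
$$M(\alpha)\le\frac C{\log q}M(\alpha+d)+Cq\Big(\frac{\log m}m+\frac1d\Big).$$
When $d<2q$ the same inequality follows from $e\le C$.

Fix $q$ so that the first coefficient is at most $1/4$. Iterate from $\alpha=m/8$, using $d=2^{-j-4}m$ for $j=0,1,\dots$. This yields
$$M(m/8)\le C\sum_{j\ge0}4^{-j}\,\frac{\log m+2^j}m\le C\,\frac{\log m}m.\qquad\square$$

We can now prove the theorems.

*Proof of Theorem 3.2.* Approximating sequences exist: approximate $\partial\Omega$ by smooth Jordan curves, follow each by an edge path of sufficiently small mesh, and erase the small loops. Fix any such sequence.

By Radó's theorem [P, Theorem 2.11], normalized Riemann maps $\varphi_n$ of the disc onto $\Omega_n$ converge uniformly on the closed disc to a Riemann map onto $\Omega$. Lemma 3.5 shows that the maps $f_n\circ\varphi_n$ are equicontinuous and that $\max s_v\to0$. In particular the widths and heights of the tiled rectangles are bounded. Along a subsequence, $f_n$ converges uniformly on $\overline\Omega$ to a continuous map $f=x+iy$ into a rectangle $R=[0,W]\times[0,H]$ of area one. This map takes each side into the corresponding side.

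For neighbors we have $|f_n(u)-f_n(v)|\le s_u+s_v$. The Dirichlet integrals of the $f_n$ are therefore bounded, and $f\in W^{1,2}(\Omega)$.

We next derive (3.1). Define $\sigma^n:\mathbf C\to\mathbf R^k$ on each cell $\epsilon_n(\lambda+P_0)$ by
$$\sigma^n_j=\epsilon_n^{-1}s_{\epsilon_n(v_j+\lambda)},$$
with the value $0$ if the vertex is not in $\mathbb K_n$. Then $\int|\sigma^n|^2=1$. We may assume that $\sigma^n$ converges weakly in $L^2$ to some $\sigma$ with $\int|\sigma|^2\le1$.

Let $P=z+\delta P_0$ have closure in $\Omega$, and put $\Lambda_n=\Lambda\cap\epsilon_n^{-1}P$. Averaging endpoints, define
$$J^n_v=\frac1{\epsilon_n\,\#\Lambda_n}\sum_{\lambda\in\Lambda_n}I_{\epsilon_n(v+\lambda)} .$$
For each vertex $v$ of $\mathbb T$ this makes sense when $n$ is large, and the intervals of neighbors intersect. If $v$ is in the orbit of $v_j$, then $|J_v^n|$ tends to the mean of $\sigma_j$ over $P$.

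Let $\lambda_1$ be either of the generators spanning $P_0$. The difference between corresponding endpoints of $J^n_{v+\lambda_1}$ and $J^n_v$ telescopes to sums along two opposite sides of $P$. By uniform convergence it tends to $\xi\cdot\lambda_1$, where $\xi$ is the mean of $\nabla x$ over $P$. After subtracting constants, a subsequence of $J^n$ thus converges to a system of slope $\xi$.

Hence the mean of $(\nabla x,\sigma)$ over $P$ belongs to $\mathcal C$. Shrinking $P$ to a Lebesgue point gives $N(\nabla x)\le|\sigma|$ almost everywhere in $\Omega$. Likewise $N(\nabla y)\le|\sigma|$. By Fact 2.7 and Lemma 2.6,
$$1=\int_\Omega\det Df\le\int_\Omega N(\nabla x)N(\nabla y)\le\int_\Omega|\sigma|^2\le1 .$$
Equality holds throughout, and (3.1) follows.

In particular $|Df|^2\le C\det Df$. Thus $f$ is a nonconstant quasiregular map, and so it is open, discrete and sense-preserving [LV]. It maps $\Omega$ into the interior of $R$ with degree one. Consequently it is a quasiconformal homeomorphism onto that interior, and it extends to a homeomorphism of the closures.

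To prove uniqueness, let $\tilde f=\tilde x+i\tilde y$ be another solution, with a rectangle of dimensions $\tilde W,\tilde H$. Fact 2.7, applied to $x+i\tilde y$, gives
$$W\tilde H=\int_\Omega\det(\nabla x,\nabla\tilde y)\le\int_\Omega N(\nabla x)N(\nabla\tilde y)\le1 .$$
Similarly $\tilde WH\le1$. The product of the left sides is $1$, so all these inequalities are equalities. It follows that $N(\nabla x)=N(\nabla\tilde y)$ and
$$\det(\nabla x,\nabla\tilde y)=N(\nabla\tilde y)^2=\det(\nabla\tilde x,\nabla\tilde y)\quad\text{almost everywhere}.$$
Hence the Sobolev function $(x-\tilde x)\circ\tilde f^{-1}$ has zero horizontal derivative. It is continuous on the closed rectangle and vanishes on the left side, so $x=\tilde x$. In the same way $y=\tilde y$. Uniqueness implies that the whole sequence $f_n$ converges.

Finally, invariance under $z\mapsto iz$ gives $N(i\xi)=N(\xi)$. Lemma 2.6 with $\eta=i\xi$ then gives $N(\xi)\ge|\xi|$. By (3.1), $|\nabla x|^2+|\nabla y|^2\le2\det Df$, which forces the Cauchy–Riemann equations. $\square$

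*Proof of Theorem 3.1.* Part (1) is contained in Theorem 3.2.

For (2), write $\epsilon=\epsilon_n$ and $\theta=\theta_n$. Let $E\subset\Omega$ be compact, choose $\delta>0$ with $4\delta<\operatorname{dist}(E,\partial\Omega)$, and put $m=\delta/\epsilon$. Discrete discs and differences now refer to the lattice $\epsilon\mathbf Z[i]$, with radii counted in lattice steps. For large $n$ all principal vertices within $3\delta$ of $E$ are deep.

Let $v$ be a principal vertex within $2\epsilon$ of $E$. The function $s^2$ is subharmonic by Lemma 3.6, and its sum is at most $1$. Fact 2.8(4) gives $s\le C\epsilon$ on $B_m(v)$. So Lemma 3.7 applies about $v$ with $S=C\epsilon$.

The discrete Laplacian of $x=\operatorname{Re}f$ is $O(\epsilon^4)$. By the maximum principle, $x$ differs on $B_{m/2}(v)$ by $O(\epsilon^2)$ from a discrete harmonic function $x_n$. Lemma 3.7 gives $h_r-x_n=O(\theta)$ on that disc. By Fact 2.8(2), $\nabla(h_r-x_n)=O(\epsilon\theta)$ at $v$. The second estimate of Lemma 3.7, and the same argument for $l,t,b$, now give the following relations between first differences:
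$$(3.7)\qquad\nabla r,\ \nabla l=\nabla x+O(\epsilon\theta),\qquad\nabla t,\ \nabla b=\nabla y+O(\epsilon\theta).$$
Thus $\nabla s=O(\epsilon\theta)$, and (3.5) yields $s_v=\epsilon\|f'(v)\|+O(\epsilon\theta)$.

For a central vertex $w$ it follows that
$$\max_{u\sim w}l_u-\min_{u\sim w}r_u=\epsilon\big(|\operatorname{Re}f'(w)|+|\operatorname{Im}f'(w)|-\|f'(w)\|\big)+O(\epsilon\theta).$$
Together with (3.2), this proves the formula for $s_w$.

If the last difference is positive, then $I_w=[\min r_u,\max l_u]$. Otherwise $I_w$ is a point of $[\max l_u,\min r_u]$, an interval of length $O(\epsilon\theta)$. In both cases (3.7) shows that the midpoint of $I_w$ is within $O(\epsilon\theta)$ of the mean of the four neighboring midpoints. The same holds vertically. Combined with (3.7), this gives $Df_n=Df+O(\theta)$ on every triangle that meets $E$, and (2) is proved.

For (3), take a small closed disc in $\Omega^*$. There is a fixed $\omega\in\{\pm1,\pm i\}$ with $\operatorname{Re}(\omega f')>|\operatorname{Im}(\omega f')|$ near this disc. By (2), for large $n$ the squares at the principal vertices $v$ and $v+\epsilon\omega$ there are nondegenerate, and their centers are farther apart horizontally than vertically. They therefore touch along a vertical side. Similarly the squares at $v$ and $v+i\epsilon\omega$ touch along a horizontal side. That is,
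$$r_v=l_{v+\epsilon\omega},\qquad t_v=b_{v+i\epsilon\omega}.$$

By Lemma 3.6 the left members are subharmonic and the right members are superharmonic. So $r,l,t,b$ are all harmonic, and hence so are $f_n$ and $s$. The functions $r,l,t,b$ converge uniformly, and Fact 2.8(2) bounds their difference quotients of every order on a smaller disc. By the Arzelà–Ascoli theorem these quotients converge uniformly to the derivatives of the limits. Finally, $s_v/\epsilon=(r_v-r_{v-\epsilon\omega})/\epsilon$ is itself such a quotient. This completes the proof. $\square$

*Concluding remarks.* 1) The restriction to $\Omega^*$ in Theorem 3.1(3) cannot be removed. The limit $\|f'\|$ of the principal side lengths is not differentiable at any point of $\Omega\setminus\Omega^*$ where $f''\ne0$.

2) By [S], the squared width of the tiled rectangle is the vertex extremal length of the family of paths joining the left and right sides. For every pattern with quarter-turn symmetry, these extremal lengths therefore converge to the classical one, with no multiplicative constant.

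3) Theorem 3.1(2) bounds the error in the derivatives by the error in the maps, up to the term $\epsilon_n\log(1/\epsilon_n)$. We have not estimated $\eta_n$, which depends on $\partial\Omega$ and on how it is approximated. We do not know whether the logarithm is needed.
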